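\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Volume entropy and scalar curvature]{The scalar curvature comparison for volume entropy fails near hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold. Its volume entropy is the exponential growth rate of balls in the universal cover $\widetilde M$,
\[
v=v(g)=\lim_{r\to\infty}\frac1r\ln\vol B_{\widetilde M}(x,r).
\]
In negative curvature it is also the topological entropy of the geodesic flow \cite{Ma}. If $\Ric\geq-(n-1)$, then $v\leq n-1$ by Bishop's theorem. We study whether the scalar curvature can replace the Ricci curvature here, that is, whether
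\begin{equation}\label{AST}
\Scal\geq-n(n-1)\quad\Longrightarrow\quad v\leq n-1 .
\end{equation}
Agol, Storm and Thurston \cite{AST} conjectured (\ref{AST}) for $n=3$. In any dimension, (\ref{AST}) and the entropy theorem of Besson, Courtois and Gallot \cite{BCG2} would imply that a hyperbolic metric has least volume among metrics with $\Scal\geq-n(n-1)$. Several neighboring inequalities do hold for negatively curved metrics with this scalar curvature bound:
\begin{itemize}
\item the entropy of the Liouville measure, which is at most $v$, is at most $n-1$ (Freire--Ma\~n\'e \cite{FM});
\item the bottom of the spectrum of $\widetilde M$, which is at most $v^2/4$, is at most $(n-1)^2/4$ (Davaux \cite{D}, Wang--Zhu \cite{WZ});
\item the volume inequality just mentioned holds near a hyperbolic metric (Besson--Courtois--Gallot \cite{BCG1}).
\end{itemize}

Kazaras, Song and Xu \cite{KSX} disproved the three-dimensional conjecture. They shorten a closed geodesic drastically by changing the metric in a very thin tube. Their metrics have large sectional curvatures of both signs and are far from the hyperbolic metric. This leaves two questions. Does (\ref{AST}) hold in negative curvature? Does it hold at least for small perturbations of a hyperbolic metric? To our knowledge no counterexample to either was known in any dimension. We show that both answers are negative in every dimension $n\geq4$.

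\begin{theorem}\label{main}
Let $(M^n,g_0)$, $n\geq4$, be a closed hyperbolic manifold containing a closed, embedded, two-sided, totally geodesic hypersurface. There are a smooth path of metrics $g_t$ through $g_0$ and a constant $c>0$ such that
\[
\Scal(g_t)\equiv-n(n-1),\qquad v(g_t)=n-1+ct^2+o(t^2).
\]
\end{theorem}

Such manifolds exist in all dimensions \cite{Mi}. Multiplying $g_t$ by a constant slightly larger than $1$ gives the following statement.

\begin{corollary}
For every $n\geq4$ and $\varepsilon>0$ there is a closed Riemannian $n$-manifold with sectional curvature in $(-1-\varepsilon,-1+\varepsilon)$ such that $\Scal>-n(n-1)$ everywhere and $v>n-1$.
\end{corollary}

The metrics $g_t$ are locally conformally flat. For $n\geq5$ we prove more: among pinched conformally flat metrics the comparison is reversed, and the reversed inequality is rigid. The pinching depends only on the dimension, and $M$ is not assumed to carry a hyperbolic metric.

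\begin{theorem}\label{reverse}
Let $M^n$, $n\geq5$, be closed and locally conformally flat, with $\Scal\leq-n(n-1)$ and with sectional curvature satisfying
\[
-\Big(1+\frac1{3n}\Big)^2\leq K\leq-\Big(1-\frac1{3n}\Big)^2 .
\]
Then $v\geq n-1$, with equality if and only if $K\equiv-1$.
\end{theorem}

Both results come from an exact formula for the entropy of a negatively curved manifold, Theorem \ref{formula} below. Let $I+A$ be the second fundamental form of the horospheres. For a conformally flat metric with $\Scal\equiv-n(n-1)$, the formula reads
\[
2n\,\big(v-(n-1)\big)=\int\Big((n-2)(\tr A)^2+(n-4)|A|^2\Big)\,dm+O\big(\sup|A|^3\big)
\]
for small $A$. Here $m$ is a probability measure on the unit tangent bundle built from the Patterson--Sullivan measure. The coefficient $n-4$ accounts for the dimensions in the two theorems.

We integrate by parts against $m$ using the divergence formula of Ledrappier and Wang \cite[Theorem 1]{LW}. In negative curvature this technique, and its application to the trace of the Riccati equation, go back to Knieper \cite{K}, Ledrappier \cite{L} and Yue \cite{Y}. We apply it in addition to the Einstein tensor and to a quadratic function of $A$, and this eliminates the trace-free Ricci tensor. The conformal classes of the $g_t$ are the classical bending deformations \cite{La,JM}. Second derivatives of entropy were computed by other methods by Pollicott \cite{P} and Flaminio \cite{Fl}. Flaminio found a related phenomenon: at fixed volume, a hyperbolic metric need not locally maximize the Liouville entropy.

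Section 2 contains the entropy formula. In Section 3 we deduce Theorem \ref{reverse}. In Section 4 we expand the formula at a hyperbolic metric and construct the path of Theorem \ref{main}.

\section{A formula for the entropy}

In this section $M^n$ is closed and negatively curved, $n\geq3$, and $\Gamma=\pi_1(M)$. We first recall some standard facts. Fix $o\in\widetilde M$. For $\xi$ in the ideal boundary $\partial\widetilde M$, let $b_\xi$ be the Busemann function with $b_\xi(o)=0$. By the stable manifold theorem $b_\xi$ is smooth, and its derivatives at $x$ depend continuously on $(x,\xi)$. We identify $\widetilde M\times\partial\widetilde M$ with the unit tangent bundle $S\widetilde M$ by
\[
(x,\xi)\mapsto u=-\nabla b_\xi(x).
\]
The sets $\widetilde M\times\{\xi\}$ project to the weak stable leaves in $SM$. An object on $SM$ will be called \emph{regular} if it is smooth along these leaves and is continuous on $SM$ together with all its leafwise derivatives. We write $\Div^s$ for the divergence along the leaves, $\varphi_s$ for the geodesic flow, and $X$ for the covariant derivative along the flow.

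The Patterson--Sullivan measure is a finite measure $\nu$ on $\partial\widetilde M$, of full support, such that
\[
e^{-vb_\xi(x)}\,dx\,d\nu(\xi)
\]
is $\Gamma$-invariant (see \cite{K,L}). After normalization this measure descends to a probability measure $m$ on $SM$, again of full support. Every regular vector field $Y$ tangent to the leaves satisfies
\begin{equation}\label{div}
\int\Div^sY\,dm=-v\int\langle Y,u\rangle\,dm .
\end{equation}
This is the negatively curved case of \cite[Theorem 1]{LW}. To check it, use a partition of unity on $M$ to assume that $Y$ is supported over a small ball. Then integrate the identity $\int\Div(e^{-vb_\xi}Y)\,dx=0$ with respect to $\nu$.

Let $U(u)=D^2b_\xi(x)$. It vanishes on $u$, and we regard it as a symmetric operator on $u^\perp$. It solves the Riccati equation
\begin{equation}\label{ricU}
XU=U^2+R_u,\qquad R_u=R(\cdot,u)u .
\end{equation}
We measure the deviation from hyperbolic space by
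\[
A=U-I,\qquad a=\tr A,\qquad\delta=v-(n-1),
\]
and we write $|A|^2=\tr A^2$. By Hessian comparison, for $0\leq\varepsilon<1$,
\begin{equation}\label{comp}
-(1+\varepsilon)^2\leq K\leq-(1-\varepsilon)^2\quad\Longrightarrow\quad-\varepsilon I\leq A\leq\varepsilon I .
\end{equation}

Let $P$ be the Schouten tensor, shifted so that it vanishes on hyperbolic metrics, and let $j$ be its trace:
\[
P=\frac1{n-2}\Big(\Ric-\frac{\Scal}{2(n-1)}\,g\Big)+\frac g2,\qquad
j=\tr P=\frac{\Scal+n(n-1)}{2(n-1)} .
\]
Put $p(u)=P(u,u)$, and let $P^\perp$ be the restriction of the form $P$ to $u^\perp$. Let $W$ be the Weyl tensor and $W_u=W(\cdot,u)u$. The decomposition of the curvature tensor gives
\begin{equation}\label{Q}
Q(u):=R_u+I=P^\perp+pI+W_u,\qquad\tr W_u=0 .
\end{equation}
Hence (\ref{ricU}) and its trace become
\begin{align}
XA&=2A+A^2+P^\perp+pI+W_u,\label{ricA}\\
Xa&=2a+|A|^2+j+(n-2)p.\label{rica}
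\end{align}
Below, $\langle P,A\rangle$ means $\tr(P^\perp A)$.

\begin{lemma}\label{parts}
Every regular function $F$ satisfies
\begin{equation}\label{flow}
\int XF\,dm=\int(a-\delta)F\,dm .
\end{equation}
In particular $\int a\,dm=\delta$. Moreover,
\begin{equation}\label{einstein}
(n+\delta)\int p\,dm=\int\Big((1+\delta-a)\,j+\langle P,A\rangle\Big)\,dm .
\end{equation}
\end{lemma}

\begin{proof}
Along a leaf we have $\nabla u=-U$. Thus $\Div^s(Fu)=XF-(n-1+a)F$, and (\ref{div}) gives (\ref{flow}). The choice $F=1$ gives $\int a\,dm=\delta$.

By the contracted Bianchi identity, the symmetric tensor $T=P-jg$ is divergence free. The vector field $Y=Tu$ therefore satisfies
\[
-\Div^sY=\langle T,U\rangle=(j-p)+\langle P,A\rangle-(n-1+a)\,j .
\]
Also $\langle Y,u\rangle=p-j$. Substituting in (\ref{div}) and using $v=n-1+\delta$, we obtain (\ref{einstein}).
\end{proof}

\begin{theorem}\label{formula}
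On every closed negatively curved manifold of dimension $n\geq3$,
\begin{equation}\label{key}
\begin{aligned}
\delta(2+\delta)(n+\delta)=\int\Big[\,&\Big(n-2+\frac{\delta+a}2\Big)a^2
+\Big((n-4)\Big(1+\frac\delta2\Big)-\frac{na}2\Big)|A|^2\\
&+(n-2)\tr A^3+(n-2)\langle W_u,A\rangle\\
&-\Big((n-1)(2+\delta)-(n-3)a\Big)j\,\Big]\,dm .
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{parts}, $\int Xa\,dm=\int a^2\,dm-\delta^2$. Integrating (\ref{rica}) therefore gives
\[
\delta(2+\delta)=\int\Big(a^2-|A|^2-j-(n-2)p\Big)\,dm .
\]
We multiply by $n+\delta$ and remove $p$ by means of (\ref{einstein}):
\begin{equation}\label{step1}
\begin{aligned}
\delta(2+\delta)(n+\delta)=\int\Big[\,&(n+\delta)\big(a^2-|A|^2-j\big)\\
&-(n-2)(1+\delta-a)j-(n-2)\langle P,A\rangle\Big]\,dm .
\end{aligned}
\end{equation}
It remains to remove $\langle P,A\rangle$. From (\ref{ricA}) and (\ref{rica}),
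\begin{align*}
\tfrac12X|A|^2&=2|A|^2+\tr A^3+\langle P,A\rangle+pa+\langle W_u,A\rangle,\\
\tfrac12X(a^2)&=2a^2+a|A|^2+ja+(n-2)pa .
\end{align*}
Set $F=\frac12\big((n-2)|A|^2-a^2\big)$. The terms in $pa$ cancel, and
\[
XF=4F+(n-2)\big(\tr A^3+\langle P,A\rangle+\langle W_u,A\rangle\big)-a|A|^2-ja .
\]
By (\ref{flow}),
\begin{align*}
-(n-2)\int\langle P,A\rangle\,dm=\int\Big[\,&(4+\delta-a)F-a|A|^2-ja\\
&+(n-2)\big(\tr A^3+\langle W_u,A\rangle\big)\Big]\,dm .
\end{align*}
Insert this in (\ref{step1}). The coefficients of $a^2$, $|A|^2$ and $j$ are, respectively,
\begin{align*}
(n+\delta)-\tfrac12(4+\delta-a)&=n-2+\tfrac12(\delta+a),\\
-(n+\delta)+\tfrac12(n-2)(4+\delta-a)-a&=(n-4)\big(1+\tfrac\delta2\big)-\tfrac n2a,\\
-(n+\delta)-(n-2)(1+\delta-a)-a&=-(n-1)(2+\delta)+(n-3)a .
\end{align*}
This is (\ref{key}).
\end{proof}

\section{The reversed comparison}

We now prove Theorem \ref{reverse}. Its hypotheses give $W=0$ and $j\leq0$. By (\ref{comp}), the eigenvalues of $A$ have absolute value at most $1/(3n)$. Since $\delta=\int a\,dm$, it follows that
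\[
|a|\leq\frac13,\qquad|\delta|\leq\frac13,\qquad|A|^2\leq\frac1{9n},\qquad(n-2)\,|\tr A^3|\leq\frac13|A|^2 .
\]
In particular $(n-1)(2+\delta)-(n-3)a>0$, so the term of (\ref{key}) containing $j$ is nonnegative. We also have
\[
\frac n2|a|\,|A|^2\leq\frac n4\big(a^2+|A|^4\big)\leq\frac n4a^2+\frac1{36}|A|^2 .
\]
The integrand in (\ref{key}) is therefore at least
\[
\Big(\frac{3n}4-\frac73\Big)a^2+\Big(\frac56(n-4)-\frac13-\frac1{36}\Big)|A|^2 .
\]
For $n\geq5$ we conclude that
\[
\delta(2+\delta)(n+\delta)\geq\frac{17}{36}\int|A|^2\,dm .
\]
The factors $2+\delta$ and $n+\delta$ are positive, so $\delta\geq0$.

Suppose that $\delta=0$. Since $A$ is continuous and $m$ has full support, $A$ vanishes identically. Then $R_u=-I$ for every $u$ by (\ref{ricU}), which means $K\equiv-1$. Conversely, $K\equiv-1$ gives $v=n-1$. This proves Theorem \ref{reverse}.

\section{Deformations of hyperbolic metrics}

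Let $g_t$ be a smooth path of metrics on $M$ with $g_0$ hyperbolic. A subscript $t$ refers to $g_t$, and a dot denotes the derivative at $t=0$. The sectional curvature of $g_t$ is $-1+O(t)$. Hence Section 2 applies for small $t$, and (\ref{comp}) and Lemma \ref{parts} give
\begin{equation}\label{small}
\sup|A_t|=O(t),\qquad\delta_t=O(t).
\end{equation}
We view each $m_t$ as a measure on $TM$ carried by the $g_t$-unit vectors.

\begin{lemma}\label{weak}
As $t\to0$, $m_t$ converges weakly to the normalized Liouville measure $\lambda$ of $g_0$.
\end{lemma}

\begin{proof}
The $m_t$ are supported in a fixed compact set. Let $\mu$ be a weak limit along a sequence $t\to0$. It is a probability measure on the unit tangent bundle of $g_0$.

Let $Y:TM\to TM$ be a smooth map preserving each fiber. For every $t$ it defines a regular vector field along the weak stable leaves of $g_t$. By the chain rule,
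\[
\Div^s_tY(u)=\Div^h_tY(u)-\tr\big(d^{\,\mathrm{fib}}_uY\circ U_t(u)\big),
\]
where $\Div^h_t$ is the trace of the horizontal covariant derivative and $d^{\,\mathrm{fib}}$ is the derivative along the fiber. By (\ref{small}), $U_t(u)$ differs from the $g_t$-orthogonal projection onto $u^\perp$ by $O(t)$, uniformly in $u$. We may therefore pass to the limit in (\ref{div}):
\[
\int\Big(\Div^s_0Y+(n-1)\langle Y,u\rangle\Big)\,d\mu=0 .
\]

Lift $\mu$ to a $\Gamma$-invariant measure $\widetilde\mu$ on $S\mathbb H^n=\mathbb H^n\times S^{n-1}$. For the hyperbolic metric this identification is smooth. Summing translates under $\Gamma$ shows that the last identity holds for $\widetilde\mu$ and every smooth compactly supported $Y$. Take
\[
Y(x,\xi)=e^{(n-1)b_\xi(x)}f(\xi)Z(x),
\]
with $f$ smooth and $Z$ a smooth compactly supported vector field on $\mathbb H^n$. We get
\[
\int f(\xi)\,\Div Z(x)\,e^{(n-1)b_\xi(x)}\,d\widetilde\mu=0 .
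\]
Thus, for every $f$, the projection to $\mathbb H^n$ of $fe^{(n-1)b}\widetilde\mu$ is a constant multiple of the volume. It follows that $\widetilde\mu=e^{-(n-1)b_\xi(x)}dx\,d\sigma(\xi)$ for a finite measure $\sigma$ on $S^{n-1}$.

The function $x\mapsto\int e^{-(n-1)b_\xi(x)}d\sigma(\xi)$ is the Poisson integral of $\sigma$. It is harmonic and $\Gamma$-invariant, hence constant. By uniqueness of the Poisson representation, $\sigma$ is a multiple of the visual measure at $o$. Therefore $\mu=\lambda$.
\end{proof}

\begin{proposition}\label{second}
Suppose that $\Scal(g_t)\equiv-n(n-1)$ and $\dot W=0$. On the unit tangent bundle of $g_0$ define
\[
B(u)=-\int_0^\infty e^{-2s}\big(\dot P^\perp+\dot p\,I\big)(\varphi_su)\,ds,\qquad\dot p(u)=\dot P(u,u),
\]
where the normal spaces along a geodesic are identified by parallel transport. Then $v(g_t)=n-1+ct^2+o(t^2)$, with
\[
c=\frac1{2n}\int\Big((n-2)(\tr B)^2+(n-4)|B|^2\Big)\,d\lambda .
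\]
If $n\geq4$ and $\dot P\not\equiv0$, then $c>0$.
\end{proposition}

\begin{proof}
We have $j_t=0$ and $W_t=O(t^2)$. By (\ref{small}), formula (\ref{key}) reduces to
\begin{equation}\label{expand}
\big(2n+O(t)\big)\,\delta_t=\int\Big((n-2)a_t^2+(n-4)|A_t|^2\Big)\,dm_t+O(t^3).
\end{equation}
Since $A_t$ is bounded, integrating (\ref{ricA}) along a $g_t$-geodesic gives
\[
A_t(u)=-\int_0^\infty e^{-2s}\big(Q_t+A_t^2\big)(\varphi^t_su)\,ds .
\]
Here $A_t^2=O(t^2)$. By (\ref{Q}), $Q_t/t$ converges uniformly to $\dot P^\perp+\dot pI$. On bounded time intervals, the geodesics and the parallel transport of $g_t$ converge uniformly to those of $g_0$. The factor $e^{-2s}$ controls the remaining times. Hence, with the unit tangent bundles identified by rescaling,
\[
a_t^2/t^2\to(\tr B)^2,\qquad|A_t|^2/t^2\to|B|^2
\]
uniformly. The expansion now follows from (\ref{expand}) and Lemma \ref{weak}.

Since $P_0=0$ and $j_t=0$, the tensor $\dot P$ is trace free. The continuous function $\tr B$ therefore satisfies
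\[
X(\tr B)=2\tr B+(n-2)\,\dot p .
\]
If $n\geq4$, then $c\geq0$, and $c=0$ forces $\tr B\equiv0$. In that case $\dot P(u,u)=0$ for every $u$, so $\dot P\equiv0$.
\end{proof}

We turn to the construction of the path. Let $\Sigma$ be a component of the hypersurface in Theorem \ref{main}. It has a collar $(-r_0,r_0)\times\Sigma$ on which
\[
g_0=dr^2+\cosh^2r\;g_\Sigma,
\]
with $g_\Sigma$ hyperbolic. Fix $0<r_1<r_0$ and a smooth function $\chi(r)\geq0$, not identically zero, with support in $(-r_1,r_1)$. For small $t$ set
\[
\bar g_t=g_0+t\chi(r)\,dr^2 .
\]
On the collar $\cosh^{-2}r\;\bar g_t=d\rho^2+g_\Sigma$ for a new coordinate $\rho=\rho_t(r)$, and $\mathbb R\times\mathbb H^{n-1}$ is locally conformally flat. Off the support of $\chi$ the metric is unchanged. So $\bar g_t$ is locally conformally flat on $M$.

Next we normalize the scalar curvature. With the convention $\Delta=\Div\nabla$,
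\[
\Scal(e^{2f}g)=e^{-2f}\Big(\Scal(g)-2(n-1)\Delta f-(n-1)(n-2)|\nabla f|^2\Big).
\]
At any metric of scalar curvature $-n(n-1)$, the linearization in $f$ is $2(n-1)(n-\Delta)$. This is an isomorphism from $C^{k+2,\alpha}$ to $C^{k,\alpha}$ for every $k\geq0$. The implicit function theorem and elliptic regularity give a smooth path of smooth functions $f_t$, with $f_0=0$, such that
\[
g_t=e^{2f_t}\bar g_t
\]
has scalar curvature $-n(n-1)$. These metrics have $W_t=0$. To apply Proposition \ref{second} we need one more fact.

\begin{lemma}\label{nontrivial}
For this path, $\dot P\not\equiv0$.
\end{lemma}

\begin{proof}
The tensor $\dot P$ is obtained by applying a linear differential operator to
\[
\dot g=\chi\,dr^2+2\dot f\,g_0 .
\]
This operator annihilates Lie derivatives of $g_0$, because $P$ is natural and $P_0=0$. By the conformal transformation law of the Schouten tensor, it sends $2wg_0$ to $wg_0-D^2w$.

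Choose $\kappa(r)$ with $2\kappa'\cosh r=\chi$, and let $Z=\kappa\cosh r\,\partial_r$ on the collar. Then
\[
L_Zg_0=\chi\,dr^2+2\kappa\sinh r\;g_0 .
\]
So on the collar
\[
\dot g=L_Zg_0+2wg_0,\qquad w=\dot f-\kappa\sinh r .
\]

Assume that $\dot P\equiv0$. Then $D^2w=wg_0$ on the collar. Since $\Sigma$ is totally geodesic, $\Delta_\Sigma w=(n-1)w$ on $\Sigma$. As $\Sigma$ is closed, $w$ vanishes there. For $e$ tangent to $\Sigma$ we have $e(\partial_rw)=D^2w(e,\partial_r)=0$, so $\partial_rw$ is a constant $C$ on $\Sigma$. Solving $\partial_r^2w=w$ along the normal geodesics gives $w=C\sinh r$, that is,
\[
\dot f=(\kappa+C)\sinh r .
\]
Near $r=\pm r_1$ the function $\kappa+C$ takes constant values $C_\pm$, and $C_+>C_-$ by the choice of $\chi$.

Let $N$ be the complement of $\{|r|<r_1\}$ in $M$. Near $N$ we have $\dot g=2\dot fg_0$. Hence $D^2\dot f=\dot fg_0$ and $\Delta\dot f=n\dot f$ there. The outward normal $\eta$ of $N$ is $\mp\partial_r$ at $r=\pm r_1$. Green's formula gives
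\[
0\leq\int_N\big(|\nabla\dot f|^2+n\dot f^2\big)=\int_{\partial N}\dot f\,\partial_\eta\dot f
=-(C_+^2+C_-^2)\sinh r_1\,\cosh^nr_1\,\vol\Sigma<0 .
\]
This contradiction proves the lemma.
\end{proof}

Theorem \ref{main} follows from Proposition \ref{second} and Lemma \ref{nontrivial}.

\begin{remark}
The conclusion of Theorem \ref{main} holds for every closed hyperbolic manifold of dimension $n\geq4$ with a nonzero trace-free Codazzi tensor $h$. Indeed, by \cite{Fe} we can write locally
\[
h=D^2w-wg_0=\tfrac12L_{\nabla w}g_0-wg_0 .
\]
The path $g_0+th$ thus has $\dot W=0$ and $\dot P=h/2$, and its scalar curvature is $-n(n-1)+O(t^2)$. The conformal normalization above changes it only by $O(t^2)$, so Proposition \ref{second} applies.
\end{remark}

Finally, consider $n=3$. Then $W=0$ and $\tr A^3=\frac32a|A|^2-\frac12a^3$, so (\ref{key}) becomes
\[
(v-2)(v+1)=\int\Big(\det A-\frac{\Scal+6}2\Big)\,dm .
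\]
The quadratic term is now indefinite, and our argument gives no counterexample. We do not decide here whether (\ref{AST}) holds for all negatively curved $3$-manifolds.

\end{document}
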